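# Sums of Gauss–Cantor sets and the interior of the Lagrange spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of two Gauss–Cantor sets contains an interval if and only if their Hausdorff dimensions add up to more than 1. In particular, $C(2)+C(2)$ contains an interval. We deduce that the Lagrange and Markov spectra have measure zero below a threshold $t_*=3.334384\ldots$ and contain intervals immediately above it. We also show that the $k$-abelian Lagrange spectrum of Peltomäki and Whiteland contains the half-line $(t_*/(2k-1),\infty)$.

## 1. Introduction

For a bi-infinite sequence $\omega$ of positive integers put
$$\lambda_j(\omega)=[\omega_j;\omega_{j+1},\dots]+[0;\omega_{j-1},\omega_{j-2},\dots].$$
The Markov spectrum $M$ is the set of finite *Markov values* $\sup_j\lambda_j(\omega)$. The Lagrange spectrum $L\subset M$ is the set of finite *Lagrange constants* $\lambda(\alpha)=\limsup_{j\to\infty}\lambda_j(\omega)$, where $\alpha=[0;\omega_1,\omega_2,\dots]$.

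Let $\mathcal B$ be a finite set of at least two words in the positive integers, none a prefix of another. Its *Gauss–Cantor set* is $K(\mathcal B)=\{[0;g_1,g_2,\dots]:g_i\in\mathcal B\}$. For example, $C(2)=K(\{1,2\})$ has dimension $0.5312\ldots$.

### Previous results

Hall proved that $L$ contains a half-line, and Freiman showed that the largest one is $[c_F,\infty)$, with $c_F=4.5278\ldots$ (see [CF]). Moreira [M1] proved that $D(t)=\dim\{\alpha:\lambda(\alpha)\le t\}$ is continuous, and that $L\cap(-\infty,t)$ and $M\cap(-\infty,t)$ have dimension $\min\{1,2D(t)\}$. Put
$$t_1=\min\{t:D(t)=1/2\},\qquad t_*=\max\{t:D(t)=1/2\}.$$
Matheus, Moreira, Pollicott and Vytnova [MMPV] showed that $t_1=3.334384\ldots$. Their upper bound comes from a Cantor set of dimension strictly greater than $1/2$, so also $t_*=3.334384\ldots$.

Lima and Moreira [LM] conjectured that $L$ contains intervals immediately after $t_1$. The question is recalled in the recent paper [EMM]. Even the existence of an interval in $L$ below $\sqrt{12}$ is an open folklore conjecture [MMPV].

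The obstacle is a problem about sums of Cantor sets. Thickness arguments such as Hall's apply only to sufficiently thick sets. Moreira and Yoccoz [MY] proved that a dimension sum greater than 1 produces intervals for *generic* regular Cantor sets, but Gauss–Cantor sets cannot be perturbed. For these sets the dimension of the sum is known [M2].

Peltomäki and Whiteland [PW] studied the set $\mathcal L_k$ of finite $k$-abelian critical exponents of Sturmian words, where $\mathcal L_1=L$. For $k\ge2$ they proved that $\mathcal L_k$ is dense in $(\sqrt5/(2k-1),\infty)$. They asked whether it contains a half-line, and whether the largest one is $(c_F/(2k-1),\infty)$. They also noted that no interval of $L$ below $c_F$ was known.

### New results

**Theorem A.** *Let $K_1,K_2$ be Gauss–Cantor sets. Let $F$ be a real $C^1$ function near $K_1\times K_2$ whose two partial derivatives do not vanish.*

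*(a) If $\dim K_1+\dim K_2>1$, then $F(K_1\times K_2)$ is the closure of its interior.*

*(b) Otherwise $F(K_1\times K_2)$ has Lebesgue measure zero.*

In particular, $C(2)+C(2)$, $C(2)-C(2)$ and $C(2)\cdot C(2)$ contain intervals.

**Theorem B.** *The set $M\cap(-\infty,t_*)$ has measure zero, and $L\cap(t_*,t_*+\varepsilon)$ contains an interval for every $\varepsilon>0$. Thus*
$$\inf\operatorname{int}L=\inf\operatorname{int}M=t_*=3.334384\ldots.$$
*More generally, $L\cap(t',t)$ contains an interval whenever $D(t)>\max\{1/2,D(t')\}$.*

**Theorem C.** *For every $k\ge2$ we have $\mathcal L_k\supset(t_*/(2k-1),\infty)$.*

Theorem B proves the folklore conjecture, and it proves the Lima–Moreira conjecture with $t_*$ as the transition point. The formulation with $t_1$ becomes equivalent to $t_1=t_*$, that is, to $D$ having no plateau at height exactly $1/2$. We do not decide this last point.

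Theorem C shows that $\mathcal L_k$ contains a half-line strictly larger than the one proposed in [PW]. We do not claim that our half-line is maximal.

### Method

Following [MY], we seek a compact set of relative positions of $K_1$ and $K_2$ that is recurrent under renormalization. Here the positions are matrices $\phi\in\mathrm{SL}_2(\mathbb R)$, and the renormalizations $\phi\mapsto u^{-1}\phi v$ preserve Haar measure.

In Section 3 we weight the renormalizations so that the total weight leaving any point, and the total weight entering any point, are at most 1. The resulting operator still has an isolated eigenvalue of definite size. The two bounds let us treat it like a random walk, although the available steps depend on the position. Sections 4 and 5 adapt to it the dimension-increment approach to effective equidistribution of [BFLM] and of Bénard and He [BH]. Section 6 constructs the recurrent set from an eigenspace, and Section 7 gives the applications.

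## 2. Reduction to a recurrent compact set

### Words and matrices

Identify a word $g=b_1\cdots b_k$ with the matrix $\prod_i\begin{pmatrix}0&1\\1&b_i\end{pmatrix}$, acting by Möbius transformations. Reversal of words corresponds to transposition. Let $q_g$ be the lower right entry, and put $x_g=[0;b_1,\dots,b_k]$ and $y_g=x_{g^\top}$. Then
$$g(z)=x_g+\frac{\det g}{q_g^2}\,\frac{z}{1+y_gz},\qquad q_{gh}=q_gq_h(1+y_gx_h).\tag{2.1}$$
In particular $q_gq_h\le q_{gh}\le2q_gq_h$, $|x_{gh}-x_g|\le q_g^{-2}$ and $|y_{gh}-y_h|\le q_h^{-2}$.

Let $G=\mathrm{SL}_2(\mathbb R)$, with a left-invariant Riemannian metric and Haar measure. Put
$$\mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathsf a(q)=\begin{pmatrix}1/q&0\\0&q\end{pmatrix},\qquad \bar{\mathsf n}(y)=\mathsf n(y)^\top.$$
A word of even length satisfies
$$g=\mathsf n(x_g)\,\mathsf a(q_g)\,\bar{\mathsf n}(y_g).\tag{2.2}$$

Identify $X=\begin{pmatrix}a&b\\c&-a\end{pmatrix}\in\mathfrak{sl}_2$ with the polynomial $X(z)=b+2az-cz^2$, and hence with its coefficient vector in $\mathbb R^3$. By (2.2),
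$$|g^{-1}Xg|\asymp q_g^2|X(x_g)|+|X'(x_g)|+q_g^{-2}|X''|.\tag{2.3}$$
Applying this to both $g$ and $g^\top$ gives
$$|X(x_g)|\,|Y^\top(y_g)|\lesssim q_g^{-4}|X||Y|\qquad\text{if }Y=g^{-1}Xg.\tag{2.4}$$
For $X\neq0$, the set $\{z\in[0,1]:|X(z)|\le t|X|\}$ lies in two intervals of length $O(\sqrt t)$.

We use the standard dimension theory of regular Cantor sets [PT, Ch. 4]. The dimension $d$ of $K=K(\mathcal B)$ lies in $(0,1)$. It is the value of $s$ at which $\sum_{g\in\mathcal B^N}q_g^{-2s}$ has exponential growth rate zero, so it is unchanged by reversing the words. The set $K$ is Ahlfors $d$-regular, and a cylinder $gK$ has measure $\asymp q_g^{-2d}$.

Call $\mathcal B$ an *even alphabet* if all its words have the same even length.

**Lemma 2.1.** *If $0<s<\dim K(\mathcal B)$, there is an even alphabet $\mathcal B'$, made of concatenations of words of $\mathcal B$, with $\dim K(\mathcal B')>s$. We may arrange that a decreasing Möbius map sends $K(\mathcal B')$ onto the Cantor set of another even alphabet.*

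*Proof.* For large $N$, pigeonholing gives a set $\mathcal C\subset\mathcal B^N$ of words with a common length and a common last digit $b$, such that $\sum_{g\in\mathcal C}(2q_g)^{-2s}>1$. Take $\mathcal B'=\mathcal C^2$. The map $z\mapsto1/(b+z)$ corresponds to moving the last digit of every word of $\mathcal B'$ to the front. ∎

Write $\varrho(g)$ for the spectral radius of $g$.

**Lemma 2.2.** *Let $S_1,S_2$ be the semigroups generated by two even alphabets. There are $g_i\in S_i$ with $\log\varrho(g_1)/\log\varrho(g_2)\notin\mathbb Q$.*

*Proof.* Otherwise the numbers $\varrho(g)$, $g\in S_1$, are units of one real quadratic field. They then lie in a discrete subgroup of $\mathbb R_{>0}$.

Take distinct words $g,h$ of the first alphabet. In an eigenbasis of $g$, let $c,c'$ be the diagonal entries of $h$, so that $\operatorname{tr}(g^nh)=c\varrho(g)^n+c'\varrho(g)^{-n}$. Since the matrices are positive, $c>0$. Now $\varrho(g^nh)/\varrho(g)^n\to c$, and discreteness gives equality for large $n$. This forces $cc'=1$, so $h$ is triangular in this basis. Thus $g$ and $h$ share a fixed point, and by Galois conjugation they share both. This contradicts $[0;g,g,\dots]\ne[0;h,h,\dots]$. ∎

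### The main proposition

**Proposition 2.3.** *Let two even alphabets have semigroups $S_1,S_2$ and Cantor sets $K_1,K_2$ of dimensions $d_1,d_2$, with $d:=d_1+d_2>1$. There is a compact set $\Lambda\subset G$ with the following properties.*

*(i) For each $\phi\in\Lambda$ there is $(u,v)\in S_1\times S_2$ with $u^{-1}\phi v\in\operatorname{int}\Lambda$.*

*(ii) There are $\psi\in\operatorname{int}\Lambda$ and $(U_k,V_k)\in S_1\times S_2$, with both lengths tending to infinity, such that $U_k\psi V_k^{-1}$ is bounded.*

*Proof of Theorem A(a), assuming Proposition 2.3.* Cylinders are Möbius images of the whole Cantor set, so it suffices to show that the interior is nonempty. By passing to cylinders and using Lemma 2.1, we may assume that both alphabets are even and that the partial derivatives of $F$ have opposite signs. We may also assume $\Lambda=-\Lambda$.

Take $g_1,g_2$ from Lemma 2.2, with attracting fixed points $z_1,z_2$. For $t$ near $t_0=F(z_1,z_2)$, the level set $\{F=t\}$ near $(z_1,z_2)$ is a graph $\{(f_t(z),z)\}$. Here $f_t(z)$ is jointly $C^1$ and $f_t'>0$. Represent the affine approximation of $f_t$ at $x_v$ by
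$$\mathsf l_{t,v}=\mathsf n(f_t(x_v))\,\mathsf a\big(f_t'(x_v)^{-1/2}\big)\,\mathsf n(-x_v).$$
By (2.2), the matrix $\Phi_t(u,v)=u^{-1}\mathsf l_{t,v}v$ equals
$$\bar{\mathsf n}(-y_u)\ \mathsf n\big(q_u^2(f_t(x_v)-x_u)\big)\ \mathsf a\Big(\frac{q_v}{q_u\sqrt{f_t'(x_v)}}\Big)\ \bar{\mathsf n}(y_v).\tag{2.5}$$

*Entering $\Lambda$.* In (ii), pass to a subsequence with $(y_{U_k},y_{V_k})\to(y_1,y_2)$. By (2.2), the lower left entry of $\bar{\mathsf n}(y_{U_k})\psi\bar{\mathsf n}(-y_{V_k})$ is $O(q_{U_k}^{-1}q_{V_k}^{-1})$. Hence
$$\pm\psi=\bar{\mathsf n}(-y_1)\mathsf n(b)\mathsf a(s)\bar{\mathsf n}(y_2)$$
for some $b\in\mathbb R$ and $s>0$.

Fix a large $k$, and put $u=g_1^iU_k$ and $v=g_2^jV_k$. Then
$$\log(q_v/q_u)=j\log\varrho(g_2)-i\log\varrho(g_1)+\text{const}+o(1).$$
We can therefore let $i,j\to\infty$ so that $q_v/q_u\to s\sqrt{f_{t_0}'(z_2)}$. For $t=F(x_u+bq_u^{-2},x_v)$, formula (2.5) then gives $\Phi_t(u,v)\in\operatorname{int}\Lambda$. With $u,v$ fixed, this holds on an open interval of values of $t$.

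*Staying in $\Lambda$.* By (i) and compactness, there is a neighbourhood $\mathcal N$ of the identity such that every $\phi\in\Lambda$ admits $(u',v')$ with $u'^{-1}\phi\mathcal Nv'\subset\Lambda$. We have
$$\Phi_t(uu',vv')=u'^{-1}\,\Phi_t(u,v)\,\big(v^{-1}\mathsf l_{t,v}^{-1}\mathsf l_{t,vv'}v\big)\,v'.$$
As $q_v\to\infty$, the affine map $\mathsf l_{t,v}^{-1}\mathsf l_{t,vv'}$ has slope $1+o(1)$ and moves $x_v$ by $o(q_v^{-2})$, uniformly in $t$ and $v'$. So the factor in parentheses lies in $\mathcal N$ once $v$ is long enough.

For each $t$ in our interval we can thus extend $(u,v)$ indefinitely while keeping $\Phi_t(u,v)\in\Lambda$. By (2.5), $f_t(x_v)-x_u\to0$. The limit of $(x_u,x_v)$ is a point of $K_1\times K_2$ at which $F=t$. ∎

## 3. The renormalization operator

Sections 3–6 prove Proposition 2.3.

**Conventions.** Constants $C,c$, and those implied by $\lesssim$, depend only on the alphabets. An *exponent* is a positive number depending only on the alphabets. The parameter $\delta>0$ is chosen small in terms of finitely many constants and exponents. Constants in $\lesssim_\delta$, and the thresholds implicit in the word "large", may depend on $\delta$. It is essential that exponents do not.

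Let $C_1$ be twice the largest $q_g$ in the two alphabets. Put
$$\mathcal W_i=\{g\in S_i:\delta^{-1/2}\le q_g\le2C_1^2\delta^{-1/2}\},\qquad\mathcal W=\mathcal W_1\times\mathcal W_2.$$
The corresponding cylinders have bounded overlap. Ahlfors regularity gives, for intervals $J$ with $|J|\ge\delta$,
$$\#\{g\in\mathcal W_i:x_g\in J\}+\#\{g\in\mathcal W_i:y_g\in J\}\lesssim(|J|/\delta)^{d_i}.\tag{3.1}$$

Fix an exponent $\beta<d_2-d_2/d$, and put $\theta=\beta/8$. Let $C_0$ be a large constant, specified in Lemma 3.2, and let $\Omega=\{\phi\in G:\|\phi\|\le2C_0\}$. Choose a smooth $\chi:G\to[0,1]$ supported in $\Omega$ and equal to 1 where $\|\phi\|\le C_0$.

For $w=(u,v)\in\mathcal W$ write $w\phi=u^{-1}\phi v$. With sums over $w'=(u',v')\in\mathcal W$, define
$$\begin{aligned}
b_w(\phi)&=\delta^{d-1}\chi(\phi)^2\chi(w\phi)^2,\\
I_w^+(\phi)&=1+\sum_{w'}b_{w'}(\phi)\,(\delta+|x_v-x_{v'}|)^{-\beta},\\
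I_w^-(\psi)&=1+\sum_{w'}b_{w'}(w'^{-1}\psi)\,(\delta+|y_v-y_{v'}|)^{-\beta}.
\end{aligned}$$
Our weights and operator are
$$p_w(\phi)=\frac{b_w(\phi)}{2I_w^+(\phi)I_w^-(w\phi)},\qquad Tf(\phi)=\sum_{w\in\mathcal W}p_w(\phi)f(w\phi).$$
The operator $T$ acts on $L^2(\Omega)$. It also acts on the dense subspace $\mathrm{Lip}$ of Lipschitz functions on $G$ vanishing outside $\Omega$, which we norm by the supremum plus the Lipschitz constant.

A *path* of length $k$ is an element $\mathbf w=(w_1,\dots,w_k)\in\mathcal W^k$. Write $U_j=u_1\cdots u_j$, $V_j=v_1\cdots v_j$, $U=U_k$, $V=V_k$ and $\mathbf w\phi=U^{-1}\phi V$. For small $\delta$,
$$\delta^{2k}\le q_U^{-2},\,q_V^{-2}\le\delta^k.$$
We have $T^kf(\phi)=\sum_{\mathbf w}p_{\mathbf w}(\phi)f(\mathbf w\phi)$, where $p_{\mathbf w}$ is the product of the weights along the path. Put $\bar p_{\mathbf w}(\psi)=p_{\mathbf w}(\mathbf w^{-1}\psi)$.

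The size of $\mathcal W$ and the Lipschitz constants of $w^{\pm1}$ and $p_w$ are bounded by fixed powers of $1/\delta$. So there is an exponent $A\ge20$ such that, for all $k\ge1$,
$$\operatorname{Lip}(\mathbf w^{\pm1}),\quad\sum_{\mathbf w\in\mathcal W^k}\operatorname{Lip}(p_{\mathbf w}),\quad\|T^k\|_{\mathrm{Lip}\to\mathrm{Lip}}\ \le\ \delta^{-Ak}.\tag{3.2}$$

**Lemma 3.1 (non-concentration).** *For every $\phi$ and every interval $J$,*
$$\sum_{w\in\mathcal W:\,x_v\in J}p_w(\phi)\le|J|^{8\theta}\quad(|J|\ge\delta),\qquad
\sum_{\mathbf w\in\mathcal W^k:\,x_V\in J}p_{\mathbf w}(\phi)\lesssim_\delta|J|^{2\theta}\quad(|J|\ge\delta^{2k}).$$
*The same bounds hold with $(\bar p,y)$ in place of $(p,x)$. Moreover, $\sum_{\mathbf w}p_{\mathbf w}\le1$ and $\sum_{\mathbf w}\bar p_{\mathbf w}\le1$.*

*Proof.* Let $m=\sum_{x_v\in J}b_w(\phi)$. For $x_v\in J$ we have $I_w^+(\phi)\ge m(2|J|)^{-\beta}$. This gives the first bound, and $J=[0,1]$ gives the bound on total weight.

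Suppose $|J|\le\delta^{2i}$ with $i\le k$, and $x_V\in J$. For $j<i$, the set $V_j^{-1}(J)\cap[0,1]$ is an interval of length $O(\delta)$ within $\delta$ of $x_{v_{j+1}}$. By (3.1), there are at most $C^i$ possible sequences $v_1,\dots,v_i$. By the first bound, each carries weight at most $\delta^{8\theta i}$. The total is at most $\delta^{4\theta i}$, which gives the second bound.

For $\bar p$, use $I^-$ and read the paths backwards. ∎

**Lemma 3.2.** *The spectral radius of $T$ on $L^2(\Omega)$ is at least a constant $c_0\in(0,1)$ independent of $\delta$.*

*Proof.* **Step 1: transversality.** We claim that, for $g,h$ in a fixed compact subset of $G$,
$$\int_1^2I_w^\pm(g\,\mathsf a(s)\,h)\,ds\lesssim1.\tag{3.3}$$
This is a form of the energy estimate behind Marstrand's projection theorem.

Put $\zeta=h(x_{v'},1)^\top$ and $\xi=g^{-1}(x_{u'},1)^\top$. Both vectors have norm $\asymp1$. If $b_{w'}(g\mathsf a(s)h)\ne0$, then $u'^{-1}g\mathsf a(s)hv'$ is bounded. Its upper right entry gives
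$$|s^{-1}\zeta_1\xi_2-s\zeta_2\xi_1|\lesssim\delta.$$
The set of such $s\in[1,2]$ has measure
$$\lesssim\frac{\delta}{\delta+|\zeta_1\xi_2|+|\zeta_2\xi_1|}\lesssim\sum_{i=1}^2\frac{\delta}{\delta+|\xi_i|+|\zeta_i|}.$$
There are points $e_i,e_i'\in[0,1]$, depending only on $g,h$, with $|\xi_i|\gtrsim|x_{u'}-e_i|$ and $|\zeta_i|\gtrsim|x_{v'}-e_i'|$. So the integral of $I_w^+-1$ is
$$\lesssim\sum_{i=1}^2\sum_{u',v'}\delta^d(\delta+|x_{u'}-e_i|)^{-d_1/d}(\delta+|x_{v'}-e'_i|)^{-d_2/d}(\delta+|x_{v'}-x_v|)^{-\beta}.$$
This is bounded, by (3.1), because $d_1/d<d_1$ and $d_2/d+\beta<d_2$. The same proof applies to $I_w^-$, since $(u'\psi v'^{-1})^{-\top}=(u'^\top)^{-1}\psi^{-\top}v'^\top$.

**Step 2: balanced paths.** Call a path *balanced* if all the ratios $q_{U_j}/q_{V_j}$ lie in $[(2C_1)^{-2},(2C_1)^2]$.

For $R\ge1$, the cylinders with $R<q_g\le C_1R$ cover $K_i$, so there are $\gtrsim R^{2d_i}$ of them. Hence $\mathcal W$ contains $\gtrsim\delta^{-d}$ pairs with $q_u\ge2q_v$, and $\gtrsim\delta^{-d}$ pairs with $q_v\ge2q_u$. Appending a pair of the first kind multiplies the ratio by a factor in $[1,4C_1^2]$. A pair of the second kind divides it by such a factor. Choosing the kind according to the current ratio, we obtain at least $(c\delta^{-d})^n$ balanced paths of length $n$.

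**Step 3: the weight of a balanced path.** Fix a balanced path of length $n$, and consider
$$\phi=\mathsf n(x_U)\,\bar{\mathsf n}(t)\,\mathsf a(s)\,\mathsf n(t'q_V^{-2})\,\mathsf n(-x_V),\qquad t,t'\in[0,1],\ s\in[1,2].$$
In these coordinates Haar measure is $\asymp q_V^{-2}\,dt\,dt'\,ds$.

By (2.1) and (2.2), we have $U_j^{-1}\mathsf n(x_U)=g_j\mathsf a(q_{U_j})^{-1}$ and $V_j^{-1}\mathsf n(x_V)=h_j\mathsf a(q_{V_j})^{-1}$, with $g_j,h_j$ bounded. Therefore
$$U_j^{-1}\phi V_j=g_j\,\bar{\mathsf n}(tq_{U_j}^{-2})\,\mathsf a(sq_{V_j}/q_{U_j})\,\mathsf n(t'q_{V_j}^2q_V^{-2})\,h_j^{-1}.$$
This has the form $g\mathsf a(s)h$, with $g,h$ bounded and independent of $s$. Choose $C_0$ so that $\chi=1$ at all such points.

Jensen's inequality, applied to the logarithm, and (3.3) give $\int_1^2p_{\mathbf w}(\phi)\,ds\ge(c\delta^{d-1})^n$. Since $q_V^{-2}\ge(c\delta)^n$, we get $\int_Gp_{\mathbf w}\ge(c\delta^d)^n$. Summing over balanced paths gives $\langle T^n1_\Omega,1_\Omega\rangle\ge c_0^n$. ∎

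The next lemma uses transversality in the cotangent bundle, in the spirit of Tsujii [T].

**Lemma 3.3.** *The norm of $T$ on $L^2$ modulo compact operators is $O(\delta^{2\theta})$.*

*Proof.* We use compactly supported classical pseudodifferential operators of order zero [Hö, §18.1]. Principal symbols respect products, adjoints and changes of variables. The norm of such an operator modulo compact operators is at most the supremum of the modulus of its principal symbol.

Let $\mathsf U_wf=f\circ w$, a unitary operator on $L^2(G)$. Identify $T^*G$ with $G\times\mathfrak{sl}_2$ by left translation and the trace form. Then $w$ acts by $(\phi,X)\mapsto(w\phi,v^{-1}Xv)$.

Choose a smooth function $\pi_w(X)\in[0,1]$, homogeneous of degree zero, equal to 1 when $|X(x_v)|\le\delta|X|$ and to 0 when $|X(x_v)|\ge2\delta|X|$. The function $\sqrt{p_w}$ is smooth. Let $P_w$ and $Q_w$ have principal symbols $\sqrt{p_w}\,\pi_w$ and $\sqrt{p_w}\,(1-\pi_w)$. Modulo compact operators,
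$$T=\sum_wP_w^*\,(\sqrt{p_w}\,\mathsf U_w)+\sum_w\sqrt{p_w}\,(Q_w\mathsf U_w).$$
Apply the inequality $\|\sum A_w^*B_w\|^2\le\|\sum A_w^*A_w\|\,\|\sum B_w^*B_w\|$ in the Calkin algebra. Since $\sum p_w\le1$ and $\sum\bar p_w\le1$, it suffices to show that the symbols of $\sum P_w^*P_w$ and $\sum\mathsf U_w^*Q_w^*Q_w\mathsf U_w$ are $O(\delta^{4\theta})$.

The first symbol is $\sum_wp_w(\phi)\pi_w(X)^2$. In its nonzero terms, $x_v$ lies in two intervals of length $O(\delta^{1/2})$. Lemma 3.1 gives the bound.

The second symbol, at $(\psi,Y)$, is $\sum_w\bar p_w(\psi)(1-\pi_w(vYv^{-1}))^2$. By (2.4), its nonzero terms satisfy $|Y^\top(y_v)|\lesssim\delta|Y|$. Lemma 3.1 applies again. ∎

For small $\delta$, the spectrum of $T$ in $\{|z|\ge\delta^\theta\}$ therefore consists of finitely many eigenvalues of finite algebraic multiplicity. One of them has modulus at least $c_0$. Let $\Pi$ be the spectral projection onto this part of the spectrum. Then
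$$\|T^nh\|_2\lesssim_\delta\delta^{\theta n}\|h\|_2\qquad(h\in\ker\Pi).\tag{3.4}$$
Our next goal is a pointwise version of (3.4).

## 4. A gain in dimension

Write $|Z|_\rho$ for the $\rho$-covering number of $Z$. We use Bourgain's projection theorem [B], in the form of [He, Theorem 1].

**Projection theorem.** *Given $0<\alpha<3$ and $\sigma>0$, there is $\varepsilon_0>0$ such that the following holds for small $\rho$. Let $Z$ lie in the unit ball of $\mathbb R^3$, and let $\nu$ be a probability measure on the unit sphere. Suppose that $|Z|_\rho\ge\rho^{-\alpha+\varepsilon_0}$, and that for all $t\ge\rho$, all $z$ and all unit vectors $e'$,*
$$|Z\cap B(z,t)|_\rho\le\rho^{-\varepsilon_0}t^\sigma|Z|_\rho,\qquad\nu\{e:|e\cdot e'|\le t\}\le\rho^{-\varepsilon_0}t^\sigma.$$
*Then, for $e$ outside a set of $\nu$-measure at most $\rho^{\varepsilon_0}$, every $Z'\subset Z$ with $|Z'|_\rho\ge\rho^{\varepsilon_0}|Z|_\rho$ satisfies $|e\cdot Z'|_\rho\ge\rho^{-\alpha/3-\varepsilon_0}$.*

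The statement for $(\alpha,\varepsilon_0)$ implies the statement for $(\alpha',\varepsilon_0/2)$ when $|\alpha-\alpha'|\le\varepsilon_0/2$. It is therefore uniform for $\alpha$ in compact subsets of $(0,3)$.

The next lemma is a variant of the multislicing theorem of [BH]. Let $\rho$ be a negative power of 2 and let $E\subset[0,1)^3\subset\mathfrak{sl}_2$. Let $\mathcal H(E)$ be the minimum of $\sum\ell(Q)^\alpha$ over covers of $E$ by dyadic cubes with sides $\ell(Q)\in[\rho^2,1]$. Let $N_x(E)$ be the number of unit lattice cubes that meet
$$\{(\rho^{-2}X(x),\ \rho^{-1}X'(x),\ X''):X\in E\}.$$

**Lemma 4.1.** *Given $\eta>0$, there is $\varepsilon=\varepsilon(\eta,\theta)>0$ such that the following holds for $\alpha\in[\eta,3-\eta]$ and small $\rho$. Consider finitely many weights $p_w\ge0$ with $\sum p_w\le1$, points $x_w\in[0,1]$, and sets $E_w\subset E$. Suppose that*
$$\sum_{x_w\in J}p_w\le\rho^{-\varepsilon}|J|^{2\theta}\quad(|J|\ge\rho),\qquad\sum_wp_w1_{E_w}\ge\rho^\varepsilon\quad\text{on }E.$$
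*Then $\sum_wp_wN_{x_w}(E_w)\ge\rho^{-\alpha-\varepsilon}\mathcal H(E)$.*

*Proof.* Take $\varepsilon_0$ from the projection theorem with $\sigma=\min\{\eta,\theta\}$, and let $\varepsilon$ be much smaller. Write $a\gtrapprox b$ for $a\ge\rho^{C\varepsilon}b$, with $C$ depending only on $\theta$.

We use the following observation twice.

$(*)$ *Let $Y$ be a finite nonempty set, and let $Y_w\subset Y$ satisfy $\sum p_w\#Y_w\ge\rho^{3\varepsilon}\#Y$. Then there are three indices whose points $x_{w_i}$ have mutual distances $\gtrapprox1$ and for which $\#(Y_{w_1}\cap Y_{w_2}\cap Y_{w_3})\gtrapprox\#Y$.*

Indeed, by Hölder's inequality the weighted sum of the sizes of all triple intersections is at least $\rho^{9\varepsilon}\#Y$. For suitable $C$, the triples that are not $\rho^{C\varepsilon}$-separated have total weight at most $\rho^{10\varepsilon}$.

**Step 1: discretization.** Choose a maximal $Z\subset E$ subject to $\#(Z\cap Q)\le(\ell(Q)/\rho^2)^\alpha$ for all dyadic cubes with side in $[\rho^2,1]$. Every point of $E$ lies in a cube where at least half of this bound is attained. The maximal such cubes are disjoint, so $\mathcal H(E)\le2\rho^{2\alpha}\#Z$.

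By pigeonholing, there is a family $\mathcal Q$ of $n$ dyadic cubes of side $\rho$ such that each $Z_Q=Z\cap Q$ has between $m$ and $2m$ points, and
$$m\le\rho^{-\alpha},\qquad mn\le\rho^{-2\alpha},\qquad\rho^{2\alpha}mn\gtrapprox\mathcal H(E).\tag{4.1}$$

**Step 2: inside one cube.** Fix $Q\in\mathcal Q$. Call $w$ *useful* if $\#(Z_Q\cap E_w)\ge\frac12\rho^\varepsilon\#Z_Q$. The useful indices have total weight at least $\rho^\varepsilon/2$. Let $s_w(Q)$ be the number of dyadic intervals of length $\rho^2$ that meet $\{X(x_w):X\in Z_Q\cap E_w\}$.

We claim that $s_w(Q)\ge S$ for a set of indices of weight at least $\rho^\varepsilon/4$, where $S$ is independent of $Q$ and
$$S\gtrapprox\begin{cases}m^{1/3}&\text{if }m<\rho^{-\alpha+\varepsilon_0/2},\\ \rho^{-\alpha/3-\varepsilon_0}&\text{otherwise.}\end{cases}\tag{4.2}$$

In the first case, apply $(*)$ to any set of useful indices of weight at least $\rho^\varepsilon/4$. The set $Z_Q$ has at most one point in each dyadic cube of side $\rho^2$. Lagrange interpolation at the three points therefore gives $\prod_is_{w_i}(Q)\gtrapprox m$. So every such set of indices contains one with $s_w(Q)\gtrapprox m^{1/3}$, and the claim follows.

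In the second case, rescale $Z_Q$ to unit size. It has covering number $\asymp m$ at scale $\rho$, and it has $O((t/\rho)^\alpha)$ points in any ball of radius $t\ge\rho$. Give the direction of $(1,x_w,x_w^2)$ probability proportional to $p_w$. The sublevel bound for quadratics gives $\nu\{|e\cdot e'|\le t\}\lesssim\rho^{-2\varepsilon}t^\theta$. The projection theorem now proves the claim.

**Step 3: combining the cubes.** Put $\mathcal Q_w=\{Q\in\mathcal Q:s_w(Q)\ge S\}$, so that $\sum p_w\#\mathcal Q_w\ge\rho^\varepsilon n/4$. Let $n_w$ be the $\rho$-covering number of the image of $\bigcup\mathcal Q_w$ under $X\mapsto(X(x_w),X'(x_w))$. Selecting cubes whose images are well separated shows that $N_{x_w}(E_w)\gtrsim Sn_w$.

Put $\bar n=\sum p_wn_w$. Discard the indices with $n_w>\rho^{-2\varepsilon}\bar n$, which have weight at most $\rho^{2\varepsilon}$, and apply $(*)$ to the remaining sets $\mathcal Q_w$. The kernels of the three resulting projections are spanned by the polynomials $(z-x_{w_i})^2$. These form a basis with determinant $\gtrapprox1$ in absolute value. The Loomis–Whitney inequality in this basis gives $n_{w_1}n_{w_2}n_{w_3}\gtrapprox n^2$. Hence $\bar n\gtrapprox n^{2/3}$.

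Using (4.1) and (4.2), we conclude that
$$\sum_wp_wN_{x_w}(E_w)\gtrapprox Sn^{2/3}\ge\big(Sm^{-2/3}\rho^{-\alpha/3}\big)\rho^\alpha mn\gtrapprox\rho^{-\varepsilon_0/6}\rho^{-\alpha}\mathcal H(E).$$
For small $\varepsilon$ this proves the lemma. ∎

Call $B\subset G$ *$(\alpha,r)$-small* if it is covered by at most $r^{-\alpha}$ balls of radius $r$.

**Lemma 4.2.** *For each exponent $\eta$ there is an exponent $\varepsilon$ with the following property. Let $\alpha\in[\eta,3-\eta]$, let $l$ be a large real number, and put $r=\delta^l$ and $k=\lfloor l/(2A)\rfloor$. If $B$ is $(\alpha,r)$-small, then $\{T^k1_B\ge r^\varepsilon\}$ is a union of $O_\delta(l^2)$ sets, each of which is $(\alpha-\varepsilon,r')$-small for some $r'\in[r^2,r^{1/2}]$.*

*Proof.* Take $\varepsilon_1\le1$ from Lemma 4.1 and put $\varepsilon=\varepsilon_1/(5A)$. Divide the paths of length $k$ into $O_\delta(l)$ classes, according to the dyadic $\rho$ with $\rho\le q_V^{-2}<2\rho$. Thus $\delta^{2k}/2\le\rho\le\delta^k$.

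Where $T^k1_B\ge r^\varepsilon$, some class contributes at least $2\rho^{\varepsilon_1}$. Fix a class, and let $E\subset\Omega$ be the set where it does so. All sums over paths below are over this class.

Put $R=r/\rho$. Cover $\Omega$ by charts $\phi_i\exp(R[0,1)^3)$, with the points $\phi_i$ being $cR$-separated. Define
$$E^i=\{X\in[0,1)^3:\phi_ie^{RX}\in E\},\qquad E^i_{\mathbf w}=\{X\in E^i:\mathbf w(\phi_ie^{RX})\in B\}.$$
By (3.2), moving the arguments of the weights by $O(R)$ changes them by a total of $O(\delta^{-Ak}R)\le\rho^{\varepsilon_1}$. By Lemma 3.1, we may thus apply Lemma 4.1 with weights $p_{\mathbf w}(\phi_i)$ and points $x_V$. This gives
$$\sum_i\mathcal H(E^i)\le\rho^{\alpha+\varepsilon_1}\sum_{i,\mathbf w}p_{\mathbf w}(\phi_i)N_{x_V}(E^i_{\mathbf w}).\tag{4.3}$$

We have the exact identity $\mathbf w(\phi_ie^{RX})=(\mathbf w\phi_i)\exp(RV^{-1}XV)$. By (2.3),
$$|RV^{-1}XV|\asymp r\,|(\rho^{-2}X(x_V),\rho^{-1}X'(x_V),X'')|.$$
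These vectors are small, so $\exp$ is uniformly bi-Lipschitz on them. Hence $N_{x_V}(E^i_{\mathbf w})$ is at most a constant times the number of balls $B(\psi,r)$ in the cover of $B$ that meet the $\mathbf w$-image of chart $i$.

For such a ball, $\phi_i$ is within $O(R)$ of $\mathbf w^{-1}\psi$. Given $\psi$ and $\mathbf w$, there are $O(1)$ such indices $i$. So each ball contributes
$$\lesssim\sum_{\mathbf w}\bar p_{\mathbf w}(\psi)+\rho^{\varepsilon_1}\lesssim1$$
to the double sum in (4.3). It follows that $R^\alpha\sum_i\mathcal H(E^i)\lesssim\rho^{\varepsilon_1}$.

Thus $E$ has a cover by balls whose radii $r_j$ take $O_\delta(l)$ values in $[r^2,r^{1/2}]$ and satisfy $\sum r_j^\alpha\lesssim\rho^{\varepsilon_1}$. For large $l$ this sum is at most $r^{2\varepsilon}\le r_j^\varepsilon$. Group the balls by radius. ∎

## 5. Pointwise decay

Multiples of rational matrices have discrete orbits under renormalization, and we must keep away from them. For $H\ge1$ put
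$$\mathcal R_H=\{\gamma/\sqrt{\det\gamma}:\gamma\in M_2(\mathbb Z),\ 1\le\det\gamma\le H\},\qquad\Delta_H(\phi)=\operatorname{dist}(\phi,\mathcal R_H).$$
Every $w$ preserves $\mathcal R_H$. In a fixed compact set, $\mathcal R_H$ has $O(H^2)$ points. These points are $cH^{-2}$-separated, because the squares of their entries are rationals with denominators at most $H$. Define
$$H_n=\delta^{-n/24},\qquad\mathcal D_n=\{\phi\in\Omega:\Delta_{H_n}(\phi)\ge\delta^{n/6}\}.$$

The following lemma is a drift argument in the style of [EM].

**Lemma 5.1.** *If $\phi\in\mathcal D_n$, $1\le H\le H_n$, $j\ge n/2$ and $t>0$, then*
$$T^j1_{\{\Delta_H\le t\}}(\phi)\lesssim_\delta(tH^2)^\theta.$$

*Proof.* Put $f=\Delta_H^{-\theta}$. We claim that, on $\Omega\setminus\mathcal R_H$,
$$Tf\le\delta^{\theta/3}f+C_\delta H^{2\theta}.$$
Let $c_\delta>0$ be sufficiently small. Where $\Delta_H\ge c_\delta H^{-2}$, the claim follows from (3.2) and the invariance of $\mathcal R_H$.

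Otherwise write $\phi=\psi e^X$, where $\psi$ is the nearest point of $\mathcal R_H$. If $p_w(\phi)>0$, separation shows that $w\psi$ is the nearest point of $\mathcal R_H$ to $w\phi$. Hence $\Delta_H(w\phi)\asymp|v^{-1}Xv|$. By (2.3), this is always $\gtrsim\delta|X|$. It is $\gtrsim\delta^{-1/2}|X|$ unless $|X(x_v)|\le\delta^{1/2}|X|$, and by Lemma 3.1 these exceptional $w$ have weight $O(\delta^{2\theta})$. So $Tf(\phi)\lesssim(\delta^{\theta/2}+\delta^\theta)f(\phi)$, which proves the claim for small $\delta$.

Iterating gives $T^jf(\phi)\lesssim_\delta\delta^{\theta j/3}\delta^{-\theta n/6}+H^{2\theta}\lesssim H^{2\theta}$. Apply Markov's inequality. ∎

**Lemma 5.2.** *Let $l$ be large, $r=\delta^l$ and $k=\lfloor l/(10A)\rfloor$. If $T^k1_{B(\psi,r)}(\phi)\ge\delta^{\theta k/2}$, then $\Delta_H(\phi)\le r^{1/2}$ for $H=r^{-1/8}$.*

*Proof.* Let $\mathcal P$ be the set of paths with $p_{\mathbf w}(\phi)>0$ and $\mathbf w\phi\in B(\psi,r)$. Consider the linear system
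$$\Phi V=U\Psi\qquad(\mathbf w\in\mathcal P)$$
in the eight entries of $(\Phi,\Psi)$. Its coefficients are integers of size at most $\delta^{-k}$, and $(\phi,\psi)$ satisfies it up to $O(r\delta^{-k})$. Apply Cramer's rule to a maximal independent set of equations. This gives an exact solution $(\Phi,\Psi)$ within $O(r\delta^{-8k})$ of $(\phi,\psi)$. In particular, $\Phi$ and $\Psi$ are invertible.

Suppose there is a solution $(\Phi',\Psi')$ not proportional to this one. Let $X$ and $Y$ be the traceless parts of $\Phi^{-1}\Phi'$ and $\Psi^{-1}\Psi'$. They are nonzero, and $Y=V^{-1}XV$ for all $\mathbf w\in\mathcal P$. By (2.4), each such path satisfies
$$|X(x_V)|\lesssim\delta^k|X|\qquad\text{or}\qquad|Y^\top(y_V)|\lesssim\delta^k|Y|.$$
By Lemma 3.1, paths of the first kind have total weight $O_\delta(\delta^{\theta k})$. For the second kind, replace $p_{\mathbf w}(\phi)$ by $\bar p_{\mathbf w}(\psi)$. By (3.2) the total error is at most $r\delta^{-2Ak}\le\delta^k$, so Lemma 3.1 gives the same bound. This contradicts the hypothesis.

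The solution space is therefore a line. It is spanned by an integer vector with entries $O(\delta^{-7k})$. Hence $\Phi/\sqrt{\det\Phi}\in\mathcal R_{C\delta^{-14k}}$, and this point is within $O(r\delta^{-8k})$ of $\phi$. Since $\delta^{-k}\le r^{-1/200}$, the lemma follows. ∎

**Proposition 5.3.** *For every exponent $\alpha<3$ there is an exponent $\tau\le1/3$ such that*
$$T^j1_B(\phi)\le\delta^{\tau l}$$
*whenever $l$ is large, $n\ge l/\tau$, $j\ge n/2+l/\tau$, $\phi\in\mathcal D_n$, and $B$ is $(\alpha,\delta^l)$-small.*

*Proof.* Put $r=\delta^l$ and $\alpha_0=\theta/(50A)$. Take $k$ as in Lemma 5.2 and write $T^j=T^{j-k}T^k$. Lemmas 5.1 and 5.2 give, for every ball of radius $r$,
$$T^j1_{B(\psi,r)}(\phi)\le\delta^{\theta k/2}+C_\delta r^{\theta/4}\le r^{2\alpha_0}.$$
This proves the proposition for $\alpha_0$, with $\tau=\alpha_0$.

Fix an exponent $\eta\le\alpha_0$, and take $\varepsilon$ from Lemma 4.2. Suppose that $\alpha\in[\eta,3-\eta]$ and that the proposition holds for $\alpha-\varepsilon$, with exponent $\tau$. Put $\tau'=\min\{\tau/3,\varepsilon/2\}$, and let $k$ now be as in Lemma 4.2.

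The hypotheses with $\tau'$ imply $n\ge2l/\tau$ and $j-k\ge n/2+2l/\tau$. We may therefore apply the inductive assumption to each set supplied by Lemma 4.2. This gives
$$T^j1_B(\phi)\le r^\varepsilon+T^{j-k}1_{\{T^k1_B\ge r^\varepsilon\}}(\phi)\le r^\varepsilon+O_\delta(l^2)\,r^{\tau/2}\le r^{\tau'}.$$
We reach $3-\eta$ after a number of steps independent of $\delta$. ∎

**Proposition 5.4.** *There is an exponent $\kappa$ such that, for large $n$,*
$$|T^nh(\phi)|\le\delta^{\kappa n}\|h\|_{\mathrm{Lip}}\qquad(\phi\in\mathcal D_n,\ h\in\mathrm{Lip}\cap\ker\Pi).$$

*Proof.* Normalize $\|h\|_{\mathrm{Lip}}=1$. Take $\tau$ from Proposition 5.3 for $\alpha=3-\theta/(2A+2)$. Put
$$i=\Big\lfloor\frac{\tau n}{4A+4}\Big\rfloor,\qquad l=(A+1)i,\qquad r=\delta^l,\qquad B=\{|T^ih|\ge2\delta^{\theta i/2}\}.$$
By (3.2), $|T^ih|\ge\delta^{\theta i/2}$ on the $r$-neighbourhood of $B$. By (3.4), this neighbourhood has measure $O_\delta(\delta^{\theta i})$. So $B$ is covered by $O_\delta(r^{-3}\delta^{\theta i})$ balls of radius $r$, and it is $(\alpha,r)$-small.

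Since $n-i\ge n/2+l/\tau$, Proposition 5.3 gives
$$|T^nh(\phi)|\le2\delta^{\theta i/2}+T^{n-i}1_B(\phi)\le2\delta^{\theta i/2}+\delta^{\tau l}.\qquad∎$$

## 6. Proof of Proposition 2.3

Put $c_1=c_0/2$ and $N=\lceil(A+2)/\kappa\rceil$. Neither depends on $\delta$. We now fix $\delta$, small enough for the preceding sections and such that
$$\delta^\kappa<c_1/2,\qquad\delta^{\theta/12}<c_1^{N+1}.\tag{6.1}$$
In this section all implied constants may depend on $\delta$.

**Approximating an eigenspace.** Choose an eigenvalue of $T$ of modulus at least $c_0$. Let $\mathcal E$ be its generalized eigenspace, $\Pi_0$ the spectral projection onto $\mathcal E$, and $T_0=T|_{\mathcal E}$. Then $\|T_0^{-j}\|\lesssim c_1^{-j}$. Since $\Pi$ has finite rank, there is a polynomial $P$ with $P(T)\Pi=\Pi_0$. Since $\mathrm{Lip}$ is dense, there is a linear map $\iota:\mathcal E\to\mathrm{Lip}$ with $\Pi\iota=\mathrm{id}$.

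Let $\mathbf f=(f_1,\dots,f_p)$ be a basis of $\mathcal E$. Define, componentwise,
$$\mathbf f_j=T^j\iota T_0^{-j}\mathbf f:\ G\to\mathbb C^p.$$
By Lemma 3.1 and (3.2),
$$\|\mathbf f_j\|_\infty\lesssim c_1^{-j},\qquad\|\mathbf f_j\|_{\mathrm{Lip}}\lesssim\delta^{-(A+1)j}.$$
Since $\mathbf f_j-\mathbf f=T^j(\iota-\mathrm{id})T_0^{-j}\mathbf f$, estimate (3.4) gives $\mathbf f_j\to\mathbf f$ in $L^2$.

The map $T\iota-\iota T_0$ takes values in $\mathrm{Lip}\cap\ker\Pi$. So Proposition 5.4 and (6.1) give
$$|\mathbf f_{j+1}(\phi)-\mathbf f_j(\phi)|=|T^j(T\iota-\iota T_0)T_0^{-j-1}\mathbf f(\phi)|\lesssim2^{-j}\qquad(\phi\in\mathcal D_j).\tag{6.2}$$

For $\sigma>0$ and an integer $l$, put
$$\mathbf h=(h_1,\dots,h_p)=(1-\sigma/|\mathbf f_l|)_+\,\mathbf f_l.$$
This function vanishes where $|\mathbf f_l|\le\sigma$. It satisfies the same supremum and Lipschitz bounds as $\mathbf f_l$, and $|\mathbf h-\mathbf f_l|\le\sigma$.

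Fix $\sigma$ sufficiently small. Then, for all large $l$, the vectors $\Pi_0h_1,\dots,\Pi_0h_p$ are close to $f_1,\dots,f_p$. They form a basis of $\mathcal E$ whose coordinate functionals are bounded independently of $l$.

**The recurrent set.** Take $l$ large, put $n=Nl$, and define
$$\Lambda=\{\phi:\ |\mathbf f_l(\phi)|\ge\sigma,\ \ \Delta_{H_j}(\phi)\ge\delta^{j/6}\text{ for all }l\le j\le n\}.$$
This is a compact subset of $\Omega$. Let $\Lambda^\circ\subset\operatorname{int}\Lambda$ be the set defined by the corresponding strict inequalities.

*Proof of (i).* Let $\phi\in\Lambda$. By (6.2), $|\mathbf f_n(\phi)|\ge\sigma/2$. Expand the components of $T_0^{-n}\mathbf f$ in the basis $(\Pi_0h_a)$. The coefficients are $O(c_1^{-n})$, so some $h=h_a$ satisfies
$$|T^n\iota\Pi_0h(\phi)|\gtrsim c_1^n.$$
The function $P(T)h-\iota\Pi_0h$ lies in $\ker\Pi$ and has Lipschitz norm $O(\delta^{-(A+1)l})$. By Proposition 5.4 and (6.1),
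$$|T^nP(T)h(\phi)-T^n\iota\Pi_0h(\phi)|\lesssim\delta^{\kappa n-(A+1)l}\le\delta^l=o(c_1^n).$$
Hence $|T^mh(\phi)|\gtrsim c_1^n$ for some $m\in[n,n+\deg P]$. Since $\|h\|_\infty\lesssim c_1^{-l}$, we obtain
$$T^m1_{\{|\mathbf f_l|>\sigma\}}(\phi)\gtrsim c_1^{(N+1)l}.$$
On the other hand, Lemma 5.1 and (6.1) give
$$\sum_{j=l}^nT^m1_{\{\Delta_{H_j}\le\delta^{j/6}\}}(\phi)\lesssim\delta^{\theta l/12}=o\big(c_1^{(N+1)l}\big).$$
All these estimates are uniform in $\phi\in\Lambda$. So $T^m1_{\Lambda^\circ}(\phi)>0$ for large $l$, which proves (i).

*Proof of (ii).* Let $O_k=\{\psi:\sum_{\mathbf w\in\mathcal W^k}\bar p_{\mathbf w}(\psi)>0\}$. These sets decrease to a set $O$. If $g\in L^2(\Omega)$ vanishes on $O_k$, then $T^kg=0$, so $\Pi_0g=0$. If $g$ vanishes on $O$, then $g$ is the $L^2$ limit of $g1_{\Omega\setminus O_k}$, so again $\Pi_0g=0$.

The set $\{|\mathbf f_l|>\sigma\}\setminus\Lambda^\circ$ has measure $\lesssim\sum_{j\ge l}H_j^2\delta^{j/2}$, which tends to 0. Also, $h_1$ converges in $L^2$ as $l\to\infty$. Therefore $\|h_1-h_11_{\Lambda^\circ}\|_2\to0$, and $\Pi_0(h_11_{\Lambda^\circ})\ne0$ for large $l$.

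It follows that there is a point $\psi\in\Lambda^\circ\cap O$. For every $k$, some path of length $k$ satisfies $U\psi V^{-1}\in\Omega$. This proves (ii). ∎

The proof of Theorem A(a) is now complete.

## 7. The critical case and the spectra

### Measure zero

Consider a finite strongly connected directed graph whose edges are labelled by positive integers, with distinct labels on the edges leaving each vertex. The continued fractions read along the infinite paths from a fixed base vertex form a *graph set*. Every Gauss–Cantor set is a graph set, and graph sets are also Ahlfors regular, of dimension less than 1. The next lemma therefore contains Theorem A(b).

**Lemma 7.1.** *Let $K_1,K_2$ be graph sets with $\dim K_1+\dim K_2\le1$, and let $F$ be as in Theorem A. Then $F(K_1\times K_2)$ has measure zero.*

*Proof.* Only the case of equality needs proof. Then $Z=K_1\times K_2$ is Ahlfors 1-regular. Let $\mu$ be one-dimensional Hausdorff measure on $Z$.

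Both dimensions are positive, so each graph has two distinct loops of equal even length at its base vertex. Choose loops $g_1,g_2$ by Lemma 2.2. Put $y_i=\lim_ny_{g_i^n}$ and $K_i'=\bar{\mathsf n}(y_i)K_i$. The set $K_1'\times K_2'$ has finite length and two null projections, so it is purely unrectifiable. By Besicovitch's theorem [F, Ch. 6], almost all of its projections are null. Fix $s>0$ such that both compact sets $K_1'\pm sK_2'$ are null.

Let $\varepsilon>0$. We claim that every sufficiently small ball $B(z,r)$ with $z\in Z$ contains a product of cylinders $Z'$ satisfying
$$\mu(Z')\ge c_\varepsilon r,\qquad|F(Z')|\le\varepsilon\mu(Z').$$
Choose loops $u,v$ with $q_u\asymp q_v\asymp r^{-1/2}$ and $uK_1\times vK_2\subset B(z,r)$. Put $g=ug_1^i$, $h=vg_2^j$ and $Z'=gK_1\times hK_2$. By (2.1), as $i,j\to\infty$,
$$\log(q_g/q_h)=i\log\varrho(g_1)-j\log\varrho(g_2)+c(u,v)+o(1),$$
where $c(u,v)$ is bounded and the error is uniform. For any prescribed accuracy, we can therefore choose $(i,j)$ from a fixed finite set so that
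$$\big(y_g,\ y_h,\ |\partial_2F(z)/\partial_1F(z)|\,q_g^2/q_h^2\big)$$
approximates $(y_1,y_2,s)$ to that accuracy.

By (2.1), $F(Z')$ then lies in an affine copy, of ratio $\asymp q_g^{-2}\asymp\mu(Z')$, of a small neighbourhood of $K_1'\pm sK_2'$. The neighbourhood can be made as small as we wish, and the comparison constants do not depend on it. This proves the claim.

By the Vitali covering lemma, every relatively open subset of $Z$ contains finitely many disjoint such products that carry a fixed proportion of its measure. Removing them and repeating, we cover $Z$ up to a $\mu$-null set by disjoint such products. Since $F$ is Lipschitz on $Z$, we get $|F(Z)|\le\varepsilon\mu(Z)$. ∎

### Intervals of Lagrange constants

Let $m(\mathcal B)$ be the largest Markov value of a bi-infinite concatenation of words of $\mathcal B$. The following passage from sums of Cantor sets to the spectra is of the kind used in [M1].

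**Lemma 7.2.** *Let $\mathcal B$ be an even alphabet with $\dim K(\mathcal B)>1/2$. Every neighbourhood of $m(\mathcal B)$ contains an open interval $I$ for which there are nonempty words $W(t,n)$, for $t\in I$ and $n\ge1$, with the following property. If $s_n\in I$ converges to $t$, then every $\alpha$ whose expansion ends with $W(s_1,1)W(s_2,2)\cdots$ has $\lambda(\alpha)=t$. In particular, $I\subset L$.*

*Proof.* Put $\mathcal C=\mathcal B^N\setminus\{g^N:g\in\mathcal B\}$, with $N$ so large that $\dim K(\mathcal C)>1/2$. The two extreme points of $K(\mathcal B)$ have the form $[0;g,g,\dots]$ with $g\in\mathcal B$, so they are not in $K(\mathcal C)$. Each $\lambda_j$ is a strictly monotone function of any tail lying to the right of position $j$. By compactness, $m(\mathcal C)<m(\mathcal B)$.

Let $0<\varepsilon<(m(\mathcal B)-m(\mathcal C))/2$. Choose a finite concatenation $W$ of words of $\mathcal B$ such that every sequence containing $W$ has Markov value greater than $m(\mathcal B)-\varepsilon$. Consider the sequences
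$$\cdots c_{-2}c_{-1}\,W\,c_1c_2\cdots,\qquad c_i\in\mathcal C.$$
They are parametrized by $K(\mathcal C^\top)\times K(\mathcal C)$, and their Markov values lie in $(m(\mathcal B)-\varepsilon,m(\mathcal B)]$.

Far from $W$ we have $\lambda_j\le m(\mathcal C)+\varepsilon$. So the Markov value is always attained in a fixed finite set of positions. This gives a finite closed cover of the parameter space, and one of its members contains a product of cylinders. On a sufficiently small such product, the Markov value is a sum of two Möbius functions, one of each coordinate. By Theorem A, these values include an open interval $I$.

For $t\in I$, choose such a sequence $\omega(t)$ with Markov value $t$, and put $W(t,n)=c_{-n}\cdots c_{-1}Wc_1\cdots c_n$. Consider the concatenation in the statement. In the middle half of its $n$th block, the values $\lambda_j$ differ by $o(1)$ from the corresponding values for $\omega(s_n)$. In the rest of the block they are at most $m(\mathcal C)+o(1)$. Hence their upper limit is $t$. ∎

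*Proof of Theorem B.* Suppose that $D(t)>\max\{1/2,D(t')\}$. By [M1, Lemma 2], there are alphabets $\mathcal B$ with $m(\mathcal B)<t$ and with $\dim K(\mathcal B)$ arbitrarily close to $D(t)$. By Lemma 2.1, we may take $\mathcal B$ even, with $\dim K(\mathcal B)>\max\{1/2,D(t')\}$. Since $D(m(\mathcal B))\ge\dim K(\mathcal B)$, we have $m(\mathcal B)\in(t',t)$. Lemma 7.2 gives an interval in $L\cap(t',t)$. This applies in particular to $t'=t_*$ and any $t>t_*$.

Now let $t<t''<t_*$. Consider the subshift of finite type whose allowed words of length $N$ are those that occur in sequences of Markov value at most $t$. It is invariant under reversal. For large $N$, all its Markov values are at most $t''$. The graph sets of its strongly connected components therefore have dimension at most $D(t'')\le1/2$.

By compactness, every element of $M\cap(-\infty,t]$ equals $\lambda_0(\omega)$ for some $\omega$ in this subshift. Each half of $\omega$, read outwards, eventually stays in one strongly connected component. So $M\cap(-\infty,t]$ is covered by countably many sets to which Lemma 7.1 applies, and it has measure zero. ∎

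*Proof of Theorem C.* Peltomäki and Whiteland [PW] proved that the $k$-abelian critical exponent of a Sturmian word of slope $\alpha$ equals $\ell_k(\alpha)\lambda(\alpha)$. Here $\ell_k(\alpha)$ is the length of the longest arc into which the points $0,-\alpha,\dots,-(2k-2)\alpha$ cut $\mathbb R/\mathbb Z$. For $0<\alpha<1/(2k-1)$ we have $\ell_k(\alpha)=1-(2k-2)\alpha$.

Fix $y>t_*/(2k-1)$. The function $g(\alpha)=y/(1-(2k-2)\alpha)$ maps $(0,1/(2k-1))$ homeomorphically onto $(y,(2k-1)y)$. We must solve $\lambda(\alpha)=g(\alpha)$.

There is an even alphabet $\mathcal B$ with $\dim K(\mathcal B)>1/2$ and $m(\mathcal B)\in(y,(2k-1)y)$. If $y\le t_*$, the preceding proof supplies one with $m(\mathcal B)\in(t_*,(2k-1)y)$. If $y>t_*$, take $\mathcal B=\{1,\dots,\lceil y\rceil\}^2$, for which $y<m(\mathcal B)<y+3<3y$. Let $I\subset(y,(2k-1)y)$ be an interval given by Lemma 7.2.

Choose a word $P_0$ such that every continued fraction beginning with $P_0$ lies in $g^{-1}(I)$. Given $P_{n-1}$, choose any $\alpha_n$ beginning with it, and put $P_n=P_{n-1}W(g(\alpha_n),n)$. These words define an irrational number $\alpha$, and $\alpha_n\to\alpha$. By Lemma 7.2,
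$$\lambda(\alpha)=\lim_ng(\alpha_n)=g(\alpha).$$
Hence $y=\ell_k(\alpha)\lambda(\alpha)\in\mathcal L_k$. ∎

## References

[B] J. Bourgain, *The discretized sum-product and projection theorems*, J. Anal. Math. 112 (2010), 193–236.

[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011), 231–280.

[BH] T. Bénard, W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, preprint, 2024.

[CF] T. Cusick, M. Flahive, *The Markoff and Lagrange Spectra*, Amer. Math. Soc., 1989.

[EM] A. Eskin, G. Margulis, *Recurrence properties of random walks on finite volume homogeneous manifolds*, in Random Walks and Geometry, de Gruyter, 2004.

[EMM] H. Erazo, C. Matheus, C. G. Moreira, *Boundary of the Lagrange and Markov spectra near Hall's ray*, arXiv:2611.27731.

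[F] K. Falconer, *The Geometry of Fractal Sets*, Cambridge Univ. Press, 1985.

[He] W. He, *Orthogonal projections of discretized sets*, J. Fractal Geom. 7 (2020), 271–317.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[LM] D. Lima, C. G. Moreira, *Phase transitions on the Markov and Lagrange dynamical spectra*, Ann. Inst. H. Poincaré C 38 (2021).

[M1] C. G. Moreira, *Geometric properties of the Markov and Lagrange spectra*, Ann. of Math. 188 (2018), 145–170.

[M2] C. G. Moreira, *Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps*, Math. Z. 303 (2023).

[MMPV] C. Matheus, C. G. Moreira, M. Pollicott, P. Vytnova, *Hausdorff dimension of Gauss–Cantor sets and two applications to classical Lagrange and Markov spectra*, Adv. Math. 409 (2022); arXiv:2106.06572.

[MY] C. G. Moreira, J.-C. Yoccoz, *Stable intersections of regular Cantor sets with large Hausdorff dimensions*, Ann. of Math. 154 (2001), 45–96.

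[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge Univ. Press, 1993.

[PW] J. Peltomäki, M. A. Whiteland, *On $k$-abelian equivalence and generalized Lagrange spectra*, Acta Arith. 194 (2020); arXiv:1809.09047.

[T] M. Tsujii, *Decay of correlations in suspension semi-flows of angle-multiplying maps*, Ergodic Theory Dynam. Systems 28 (2008), 291–317.
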